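\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\CC{\mathbb{C}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\cC{\mathcal{C}}
\def\cS{\mathcal{S}}
\def\bc{\mathbf{c}}
\def\ex{\operatorname{ex}}

\title{HOMFLYPT and Dubrovnik skein modules:\\ Spherical 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Przytycki conjectured that the HOMFLYPT skein module of a rational homology sphere without
incompressible surfaces is free, with a basis indexed by the multisets of nontrivial conjugacy
classes of the fundamental group. We prove this, over $\ZZ[v^{\pm1},z^{\pm1}]$, for every closed
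3-manifold with finite fundamental group. The same proof gives a basis of the two-variable
Kauffman (Dubrovnik) skein module. This covers all lens spaces, the prism manifolds and the
Poincar\'e sphere. The main tool is an analogue for closed braids of the ``wheel condition'' by
which Daugherty, Ram and Virk described the center of the affine BMW algebra. A linear function on
the skein module has a leading term which is a trace on Hecke algebras attached to closed
geodesics. This trace satisfies wheel conditions for an interval of slopes, and we solve these
conditions integrally.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The HOMFLYPT and Kauffman skein modules of a 3-manifold $M$ were introduced by Przytycki
\cite{Pr1} and Turaev \cite{Tu}. They are spanned by the links in $M$, subject to the local
relations of the Hecke algebras and of the BMW algebras, respectively. A basis of one of these
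modules is a complete extension to $M$ of the corresponding two-variable link polynomial.
Przytycki conjectured that if $M$ is a submanifold of a rational homology sphere and contains no
closed oriented incompressible surface, then its HOMFLYPT skein module is free and isomorphic to
the symmetric algebra on the nontrivial conjugacy classes of $\pi_1(M)$
(see \cite[Conj.\ IX.4.6]{Pr3} and \cite[Conj.\ 4.1]{Pr4}). The most basic closed manifolds to
which this applies are the spherical ones, that is, those with finite fundamental group.

The conjecture holds for handlebodies \cite{Pr2}. Among the spherical manifolds other than $S^3$,
bases were found for $\RR P^3$ by Mroczkowski \cite{Mr1} and for the lens spaces $L(p,1)$ by
Gabrov\v{s}ek and Mroczkowski \cite{GM}. The Dubrovnik module of $L(p,1)$ is computed in
\cite{Mr2}. An approach to lens spaces through affine braids is developed in \cite{DLP} and
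\cite{Di}. Kalfagianni and Lin \cite{KL}, and Kalfagianni \cite{Ka} in the Kauffman case,
constructed solutions of the skein relations in formal power series. These give linear functions
on the skein module, but they do not give generators or exclude torsion. Cornwell \cite{Co} found
a skein reduction for grid diagrams in $L(p,q)$ and used it to turn the series of \cite{KL} into
Laurent polynomials. For the HOMFLYPT module and cyclic groups his work comes close to our result.
We know of no earlier computation of either module for a noncyclic finite fundamental group.

The main result of this paper, Theorem \ref{main}, is that \emph{Przytycki's conjecture holds
for every spherical 3-manifold, and so does its analogue for the Dubrovnik skein module}. The
basis consists of explicit closed braids around finitely many closed geodesics. In section
\ref{sec:defns} we give the definitions, with a parameter $\kappa\in\{0,1\}$ which allows one
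proof to serve for both modules, and we describe the closed geodesics.

In section \ref{sec:wheels} we prove the algebraic part of the theorem. The argument resembles that of
Daugherty, Ram and Virk \cite[\S4]{DRV}, who found the center of the affine BMW algebra in two
steps. They first eliminate every diagram in which a strand joins two different positions. They
then show that the error made in passing a crossing is supported on a ``wheel''. The answer is a
ring of symmetric functions with a wheel condition. As they explain, imposing the condition on
the wheels $y,\zeta y,\ldots,\zeta^{r-1}y$, for a primitive $r$th root of unity $\zeta$, removes
exactly the power sums of degree divisible by $r$. Our wheel conditions concern traces instead of
central elements. A torus knot of slope $j/r$ meets each meridian disc in a wheel. Theorem
\ref{wheelthm} says that killing the wheels with slopes in an interval removes the cycles whose
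length is a denominator of one of these slopes, and that no division is needed to do so.

In section \ref{sec:short} we show how the wheel conditions arise. Given a nonzero linear function
on the skein module, we minimize length among the links on which it does not vanish. The
minimum is approached by closed braids around closed geodesics, and the curvature of $S^3$ makes
the wheels in an interval of slopes shorter than the geodesic itself. The cone comparison used
there is a standard device in the theory of geodesic nets (compare \cite{AA}), and we prove what
we need. Section \ref{sec:basis} assembles the basis. Its linear independence is proved by the
method of \cite{Li}, \cite{KL} and \cite{Ka}; the new statement is that it spans.

\section{Skein modules, closed braids and closed geodesics}\label{sec:defns}

In this section we fix notation and attach an interval of slopes to each closed geodesic of a
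spherical 3-manifold. Proposition \ref{families} matches the integers which are not denominators
of these slopes with the nontrivial conjugacy classes.

\subsection{The skein module $\cS(M)$}

Let $R=\ZZ[v^{\pm1},z^{\pm1}]$ and fix $\kappa\in\{0,1\}$. Links are framed and may be empty.
They are oriented if $\kappa=0$ and unoriented if $\kappa=1$. For an oriented 3-manifold $M$, the
\emph{skein module} $\cS(M)$ is the $R$-module generated by the isotopy classes of links in $M$,
with relations
\begin{gather}
L_+-L_-=z(L_0-\kappa L_\infty),\label{skein}\\
L^{\rm tw}=v^{-1}L,\qquad\hbox{and}\qquad L\sqcup O=\omega L,
\quad\hbox{where}\quad \omega=\kappa+\frac{v^{-1}-v}{z}.\label{loop}
\end{gather}
Here $L_+,L_-,L_0,L_\infty$ agree outside a ball, in which they are the two-strand tangles
$T,T^{-1},1,E$ (the crossings, the identity and the cup-cap). The link $L^{\rm tw}$ is $L$ with a
positive twist added to its framing, and $O$ is a trivial knot in a ball disjoint from $L$.

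For $\kappa=1$ this is the \emph{Dubrovnik skein module}. For $\kappa=0$ it is the \emph{HOMFLYPT
skein module}. If $M$ is a rational homology sphere, it is isomorphic to Przytycki's module
$\cS_3(M)$ of unframed links with the relation $v^{-1}L_+-vL_-=zL_0$. Indeed, let $w(L)\in\QQ$ be
the linking number of $L$ with its push-off. Then $v^{\lfloor w(L)\rfloor}L$ does not depend on the
framing, and $w(L_\pm)=w(L_0)\pm1$.

A link in a ball is an $R$-multiple of the empty link. We also use the following form of the usual
reduction to descending diagrams.

\begin{lemma}\label{star}
Let $P_0,\ldots,P_m$ be points on the boundary of a ball, and let $c_j$ be arcs in the boundary
from $P_0$ to $P_j$, $1\le j\le m$, which meet only at $P_0$. Every tangle with these endpoints is an
$R$-linear combination of tangles in which the strand at $P_0$ runs along one of the $c_j$.
\end{lemma}

\begin{proof}
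Choose an equator through the $P_j$ so that the arcs lie in the upper hemisphere, and draw diagrams
in the equatorial disc. Modulo diagrams with fewer crossings, \eqref{skein} makes the strand at
$P_0$ descending and puts it above all the others. It is then isotopic, up to framing, to one of
the $c_j$.
\end{proof}

\subsection{Closed braids and wheels}

Let $V=(\RR/\ZZ)\times\CC$, with coordinates $(t,w)$. A \emph{closed $n$-braid} is a link in $V$
which meets each plane $\{t\}\times\CC$ transversally in $n$ points. It is framed by a constant
vector of $\CC$, and scalars act on it through the coordinate $w$. Let $\Lambda_n$ be the
$R$-module generated by the closed $n$-braids, up to isotopy through closed braids, with the
relation $L_+-L_-=zL_0$. Thus
$$\Lambda_n=H_n/[H_n,H_n],$$
where $H_n$ is the Hecke algebra with $T_i-T_i^{-1}=z$. In particular, $\Lambda_n$ is finitely
generated.

Let $s=j/r$ be a fraction in lowest terms. A \emph{helix of slope $s$} is a closed $r$-braid $h$ of
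the form $w=ye^{2\pi ist}$, $t\in\RR/r\ZZ$, with $|y|=1$. A \emph{wheel braid of slope $s$} is a
closed braid isotopic to
\begin{equation}\label{wheelbraid}
(h+\eta\beta')\cup\eta\beta'',\qquad\hbox{with $\eta>0$ small,}
\end{equation}
where $\beta'$ is a closed $n'$-braid over the circle $\RR/r\ZZ$, $n'\ge1$, and $\beta''$ is a
closed $n''$-braid, $n''\ge0$. It consists of a satellite of the helix and an arbitrary braid
inside, and it has $rn'+n''$ strands.

\subsection{Closed geodesics in $S^3/\Gamma$}

By Perelman's theorem (see \cite{MT}), a closed 3-manifold with finite fundamental group is of the
form $M=S^3/\Gamma$, with $\Gamma\subset SO(4)$ finite and acting freely. Give $M$ the round metric.

Let $C$ be an oriented great circle. The stabilizer of the underlying circle acts freely on it, so
it is a cyclic group of rotations, of order $d=d(C)$. Let $g_C$ be the generator which moves $C$
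forward by $2\pi/d$. Then $C$ covers a prime closed geodesic $\gamma_C$ of length $2\pi/d$, possibly
with self-intersections, and every prime closed geodesic arises in this way. Identify $\RR^4$ with
$\CC^2$ so that $C$ is the unit circle of the first factor and
$g_C=\mathrm{diag}(e^{2\pi i/d},e^{2\pi iq/d})$, with $q$ prime to $d$. We identify the normal bundle
of $\gamma_C$ with $V$, compatibly with the orientation of $M$, so that its exponential map is
\begin{equation}\label{exp}
\exp(t,w)=\Big(e^{2\pi it/d}\cos|w|,\ e^{2\pi iqt/d}\,\frac{w}{|w|}\sin|w|\Big).
\end{equation}
If $h$ is a helix of slope $s$, then
\begin{equation}\label{speed}
\exp(\tau h)\quad\hbox{has speed}\quad\frac{2\pi}{d}\sqrt{\cos^2\tau+(q+ds)^2\sin^2\tau}.
\end{equation}
Call $s$ \emph{short} if $|q+ds|<1$ and \emph{null} if $|q+ds|=1$. For a null slope,
$\exp(\tau h)$ is again a closed geodesic. Define the interval
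\begin{equation}\label{IC}
I_C=\{\hbox{short slopes}\}\cup\{\hbox{null slopes which are not integers}\}.
\end{equation}
An integer $k\ge1$ is \emph{stable} for an interval $I$ if $kI\cap\ZZ=\emptyset$. It is stable for
$C$ if it is stable for $I_C$.

Let $\hat\pi$ be the set of nontrivial conjugacy classes of $\Gamma$ if $\kappa=0$, and this set
modulo inversion if $\kappa=1$.

\begin{prop}\label{families}
The oriented great circles with $d\ge2$ are partitioned into finitely many \emph{families}, which
are permuted by $\Gamma$ and by reversal of orientation, and have the following properties.
\begin{enumerate}
\item[(a)] The element $g_C$ is constant on each family. Any two members are joined by a path in
the family which, on either side of each of its points $C$, has the form $\tau\mapsto\exp(\tau h)$
for a helix $h$ around $C$ of integral null slope.
\item[(b)] Let $\cC$ contain one circle from each orbit of families, where orbits are taken under
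$\Gamma$ if $\kappa=0$, and under $\Gamma$ and reversal if $\kappa=1$. Then
$$\{(C,k)\mid C\in\cC,\ k\hbox{ stable for }C\}\longrightarrow\hat\pi,
\qquad (C,k)\longmapsto g_C^k,\qquad\hbox{is a bijection.}$$
\end{enumerate}
\end{prop}

\begin{proof}
An element $g\ne1$ has rotation angles $0<\alpha_1\le\alpha_2\le\pi$. Let $X_g$ be the set of oriented
great circles which $g$ moves forward along themselves by $\alpha_1$. By \eqref{IC}, $k$ is stable for
$C$ exactly when
$$|qk+dj|\ge k\quad\hbox{for all $j\in\ZZ$,}\qquad\hbox{with equality only if $k$ divides $j$.}$$
The inequalities say that $g=g_C^k$ is not $1$, that $C\in X_g$, and that $2\pi k/d=\alpha_1$. The
condition on equality says that, for each sign, $qk\equiv\pm k$ implies $q\equiv\pm1\pmod d$. Let
$X_g^\circ\subset X_g$ be the set where this condition holds. There are three cases.
\begin{enumerate}
\item[(1)] If $\alpha_1<\alpha_2$, then $X_g^\circ=X_g$ is one circle.
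\item[(2)] If $\alpha_1=\alpha_2<\pi$, then $g$ is the scalar $e^{i\alpha_1}$ for a unique orthogonal
complex structure, and $X_g=\CC P^1$. The condition says that $g_C$ is a scalar. It removes the
finitely many eigenlines of the nonscalar elements of $\Gamma$ which commute with $g$. On
$X_g^\circ$ the stabilizer is the group of all scalars in $\Gamma$.
\item[(3)] If $g=-1$, then $X_g=S^2\times S^2$ is the set of all oriented great circles. The condition
says that $g_C=-1$. It removes finitely many closed submanifolds of dimension at most $2$.
\end{enumerate}
In each case $X_g^\circ$ is nonempty and connected, $g_C$ is constant on it, and
$X_g^\circ=X^\circ_{g_C}$ for $C\in X_g^\circ$. Also $k=1$ is stable whenever $d\ge2$. So the distinct
sets $X_g^\circ$ partition the circles with $d\ge2$, and these are the families. Each $g\ne1$ is
$g_C^k$ for exactly one family and one stable $k$, which gives (b).

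By \eqref{exp}, the paths $\exp(\tau h)$ in (a) are the geodesics of $\CC P^1$ in case (2), and the
geodesics of the two factors $S^2$ in case (3). Finitely many such arcs join any two points of a
connected open set.
\end{proof}

\section{Wheel conditions for closed braids}\label{sec:wheels}

In this section we find generators for $\Lambda_n$ modulo wheel braids. Steps 1 and 2 of the proof
compute the errors made in passing crossings, and Step 3 eliminates the strands which join
different positions, in parallel with the two steps of \cite[\S4]{DRV}. The error term in Step 1 is
Zelevinsky's operation on linked segments \cite{Ze}, and the induction is in the spirit of the
``descent and recovery'' of \cite{De}.

\begin{thm}\label{wheelthm}
Let $I\subset\RR$ be an interval with nonempty interior, and let $J\subset\Lambda_n$ be the span of
the wheel braids with slope in $I$. There are closed braids $\beta_\lambda$, indexed by the partitions
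$\lambda$ of $n$, whose components have winding numbers $\lambda_1,\lambda_2,\ldots$, such that
$$\Lambda_n/J\quad\hbox{is spanned over $R$ by}\quad
\{\beta_\lambda\mid\hbox{every part of $\lambda$ is stable for $I$}\}.$$
\end{thm}

\begin{proof}
Draw diagrams on the torus $|w|=1$, with coordinates $(t,\phi)$, where $w=e^{2\pi i\phi}$. ``Over''
means farther from the core $w=0$. Let $\lambda=(\lambda_1\ge\cdots\ge\lambda_m)$. For $s$ in the
interior of $I$ and $\theta\in(\RR/\ZZ)^m$, define the \emph{chains}
$$A_i=\{(t,\theta_i+st)\mid 0\le t\le\lambda_i-1\},\qquad i=1,\ldots,m.$$
The chain $A_i$ has $\lambda_i$ \emph{points} on the circle $t=0$, from its first point $\theta_i$ to
its last point $\theta_i+(\lambda_i-1)s$. Call $(s,\theta)$ \emph{admissible} if these $n$ points are
distinct. A \emph{completion} is then a closed $n$-braid consisting of the chains and of $m$
\emph{free strands}. Each free strand runs once around $V$, inside $|w|<1$, from a last point to a
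first point. Equivalently, the chains pass over everything that they meet in the diagram.

Let $G_\lambda(s,\theta)$ be the span of the completions, and put
$$N_\lambda=J+\sum_{\mu>\lambda}\ \sum_{(s,\theta)}G_\mu(s,\theta),$$
where $>$ is the dominance order. Since $G_{(1^n)}(s,\theta)=\Lambda_n$, it is enough, by downward
induction on $\lambda$, to show that
\begin{equation}\label{goal}
G_\lambda(s,\theta)\subset R\beta_\lambda+N_\lambda,\qquad\hbox{and}\qquad
G_\lambda(s,\theta)\subset N_\lambda\quad\hbox{if some part is not stable.}
\end{equation}
The module $G_\lambda(s,\theta)$ is constant along admissible paths. A generic path fails to be
admissible at finitely many moments. At each of them, either $s$ is irrational and two chains
overlap, or $s$ is rational and some chains overlap themselves. Steps 1 and 2 treat these moments
and show that $G_\lambda(s,\theta)+N_\lambda$ does not depend on $(s,\theta)$.

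\smallskip\noindent
\emph{Step 1: Passing one chain across another.}\\
Suppose that $A=A_i$ and $B=A_j$, with $i<j$, overlap in $c\ge1$ points at the critical moment. In a
completion just before that moment, slide $A$ over $B$ to its other side, dragging the ends of the
free strands attached to $A$. This is an isotopy. The result is a completion unless one of these
free strands now passes over $B$, which happens exactly when $B$ extends beyond that end of $A$.
Since $\lambda_i\ge\lambda_j$, this occurs at one end at most, and then $c<\lambda_j$.

Changing the offending crossing gives a completion. Smoothing it joins $A$ to the protruding part
of $B$, and joins the rest of $B$ to the free strand. After a small straightening this is a
completion of a system in which $A$ and $B$ are replaced by $A\cup B$ and $A\cap B$. These have
$\lambda_i+\lambda_j-c>\lambda_i$ and $c$ points, so the smoothing lies in $N_\lambda$.

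\smallskip\noindent
\emph{Step 2: Passing a rational slope.}\\
Let $s$ pass through a rational number $s_0$. We may assume that at this moment different chains lie
on different helices of slope $s_0$. Just before it, lift each chain slightly outward, by an amount
which increases along the chain, and let the free strand at its last point drop steeply back.
The lifted chains stay embedded as $s$ passes $s_0$. The only collisions are those of a dropping
strand with the earlier turns of its own chain. Perform these crossing changes one at a time.

In each smoothing, the part of the chain after the crossing closes up with the part of the dropping
strand above it. This component is a closed braid in a thin neighbourhood of a helix of slope $s_0$,
and it lies over everything else that it meets. Pushing it outward gives a wheel braid. So every
smoothing lies in $J$.

\smallskip\noindent
\emph{Step 3: Joining each chain to itself.}\\
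Fix an irrational $s$ in $I$, and let $\epsilon_i\in(0,1)$ be congruent to $-\lambda_is$ modulo $1$.
Let $K_i$ be the segment of slope $s+\epsilon_i$, $0\le t\le1$, from the last point of $A_i$ to its
first point. Fix $\eta>0$ sufficiently small. For $0\le p\le m$, consider admissible $\theta$ with
$$\theta_i=-i\eta-\lambda_is\qquad\hbox{for $i\le p$.}$$
Let $G^p(\theta)$ be the span of the completions in which $K_1,\ldots,K_p$ are free strands, each
$K_i$ passing over all free strands other than $K_1,\ldots,K_{i-1}$. Then
$G^0(\theta)=G_\lambda(s,\theta)$, and $G^m(\theta)$ is spanned by a single closed braid.
We define $\beta_\lambda$ to be this braid. Its components are the curves $A_i\cup K_i$.

In Step 1 the chain of smaller index went over the other one, so the conditions on $K_1,\ldots,K_p$
are preserved there. Hence $G^p(\theta)+N_\lambda$ does not depend on
$\theta_{p+1},\ldots,\theta_m$. For the first part of \eqref{goal} it is therefore enough to prove
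$G^{p-1}(\theta)\subset G^p(\theta)+N_\lambda$ for one choice of these angles. Choose them distinct
and within $\eta^2$ of $-p\eta$. This is admissible, and all the chains $A_b$ with $b>p$ now begin
almost where the next point of $A_p$ would be.

From the last point of $A_p$ draw $K_p$, and draw the segments $c_b$ of slope nearly $s$ to the first
points of the $A_b$, $b>p$. They meet only at their common origin. The free strands other than
$K_1,\ldots,K_{p-1}$ form an arbitrary braid on $l=m-p+1$ strands. The coset decomposition
$$H_l=\sum_{j=1}^{l}T_j^{\pm1}\cdots T_{l-1}^{\pm1}H_{l-1},$$
which is the braid version of Lemma \ref{star}, writes it as a combination of braids in which the
strand leaving $A_p$ follows $K_p$ or some $c_b$ and passes over the other $l-1$ strands.

The terms with $K_p$ lie in $G^p(\theta)$. A segment $c_b$ crosses no chain, because no other point
lies within $2\eta^2$ of its origin. It crosses no $K_i$ with $i<p$ either. Indeed, in the coordinate
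$\phi+s(1-t)$ the segment $K_i$ covers $[-i\eta,-i\eta+\epsilon_i]$, while $c_b$ stays within $\eta^2$
of $-p\eta$. So $c_b$ passes over everything that it meets. After shifting $A_p$ by at most
$\eta^2$, the union $A_p\cup c_b\cup A_b$ is a chain with $\lambda_p+\lambda_b$ points. Hence the
terms with $c_b$ lie in $N_\lambda$.

\smallskip\noindent
\emph{Step 4: A part which is not stable.}\\
Let $A=A_i$ have $k$ points, with $j/k\in I$. Choose an irrational $s\in I$ so close to $j/k$ that
$\epsilon=j-ks$ is very small. Put $\theta_i=-ks$, and choose the other $\theta_b$ distinct and much
smaller than $|\epsilon|/k$. Let $K$ be the segment of slope $s+\epsilon$ from the last point of $A$
to its first point. Apply the coset decomposition, as in Step 3, to the strand leaving $A$. Modulo
$N_\lambda$, we are left with completions in which $K$ is a free strand passing over all the other
free strands.

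In the coordinate $\phi+s(1-t)$, the segment $K$ runs from $0$ to $\epsilon$. The strands of the
other chains lie at
$$\theta_b+us=\theta_b+uj/k-u\epsilon/k,\qquad 1\le u<n.$$
Each of these is either far from $0$ modulo $1$, or on the side of $0$ opposite to $\epsilon$. So
$K$ crosses no other chain, and the component $A\cup K$ lies over the rest of the link. It is
contained in a thin neighbourhood of a helix of slope $j/k$. Hence the completion is a wheel braid,
and this proves the second part of \eqref{goal}.
\end{proof}

\begin{remark}
Suppose that $j/r$ is the only reduced fraction in $I$ with denominator at most $n$. Then the
partitions in Theorem \ref{wheelthm} are those with no part divisible by $r$, as for the power sums
in the wheel rings of \cite[\S4.2]{DRV} and \cite{FJ+}. The choice of the $\beta_\lambda$ matters.
The helix of slope $2/3$ is $(1+z^2)T_1T_2+zT_1$ in $\Lambda_3$. So the usual representatives $1$
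and $T_1$ of the two remaining cycle types span the quotient by this helix only after $1+z^2$ is
inverted.
\end{remark}

\section{Shortest links}\label{sec:short}

In this section $M=S^3/\Gamma$, and $f\colon\cS(M)\to Q$ is a nonzero homomorphism of $R$-modules with
$f(\emptyset)=0$. Whether $f(L)$ vanishes does not depend on the framing of $L$. Write $|L|$ for the
length of a piecewise smooth link, and put
$$a=\inf\{\,|L|\ \mid\ f(L)\ne0\,\}.$$
Our aim is to show that, on links of length close to $a$, the function $f$ gives nonzero traces on
Hecke algebras, and that these satisfy wheel conditions.

\subsection{Closed braids around geodesics}

A \emph{cycle} is a finite set of distinct prime closed geodesics $\gamma_i$ with multiplicities
$n_i\ge1$. The geodesics are oriented if $\kappa=0$ and unoriented if $\kappa=1$. The \emph{length} of
the cycle is $\sum n_i|\gamma_i|$ and its \emph{weight} is $\sum n_i$. A \emph{decoration} $\beta$ is a
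choice of a smooth closed $n_i$-braid $\beta_i$ in the normal bundle of each $\gamma_i$. It is
\emph{generic} if the following two conditions hold.
\begin{enumerate}
\item[(i)] Braids on geodesics which differ only in orientation are disjoint.
\item[(ii)] Suppose that two nonparallel branches of the geodesics pass through a point $p$, with
common unit normal $\mathbf n$. Then
\begin{equation}\label{ell}
\ell=\langle\xi-\xi',\mathbf n\rangle\ne0
\end{equation}
for all points $\xi,\xi'\in T_pM$ of the braids on the two branches.
\end{enumerate}
Condition (ii) says that the affine lines through $\xi$ and $\xi'$ parallel to the branches are
disjoint. For generic $\beta$ and all small $\delta>0$, the curve $\exp(\delta\beta)$ is a link, of a
fixed isotopy class $L(\beta)$. Since the $\gamma_i$ are geodesics,
\begin{equation}\label{second}
|\exp(\delta\beta)|=\sum n_i|\gamma_i|+\delta^2\,\mathcal Q(\beta)+O(\delta^3),
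\end{equation}
where the second variation $\mathcal Q$ is continuous in the $C^1$ topology. A cycle is \emph{active}
if it has length $a$ and $f(L(\beta))\ne0$ for some generic decoration $\beta$.

\begin{prop}\label{exists}
There is an active cycle.
\end{prop}

\begin{proof}
Choose smooth links $L^{(j)}$ with $f(L^{(j)})\ne0$ and $|L^{(j)}|\to a$. A sublink contained in a ball
disjoint from the rest contributes a scalar factor, and can be deleted. So we may assume that
\begin{equation}\label{nonsplit}
\hbox{every embedded closed ball which meets $L^{(j)}$ meets it on its boundary.}
\end{equation}
Pass to a subsequence so that the length measures of the $L^{(j)}$ converge weakly to a measure
$\mu$. All radii below are less than the injectivity radius. By \eqref{nonsplit}, the ball of radius
$r$ about a point of $L^{(j)}$ contains length at least $r$ of $L^{(j)}$. Hence every neighbourhood of
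the support of $\mu$ contains $L^{(j)}$ for large $j$.

\smallskip\noindent
\emph{Step 1: The support of $\mu$ lies in a finite union of geodesic segments.}\\
Fix $x\in M$ and let $B_r$ be the ball of radius $r$ about $x$. Put
$$m(r)=\mu(B_r),\qquad \nu_j(r)=\#(L^{(j)}\cap\partial B_r),\qquad \nu(r)=\liminf_j\nu_j(r).$$
Shrinking the tangle in $B_r$ towards $x$, and joining it to $\partial B_r$ by radii, is an isotopy.
The resulting link has length at least $a$. Together with the coarea formula and Fatou's lemma, this
gives, for almost all $r<r'$,
\begin{equation}\label{cone}
m(r)\le r\,\nu(r)\qquad\hbox{and}\qquad \int_r^{r'}\nu\ \le\ m(r')-m(r).
\end{equation}
So $m(r)/r$ is nondecreasing. Let $\Theta$ be its limit at $0$. Since $\nu$ takes integer values,
$\nu\ge\lceil\Theta\rceil$ almost everywhere. Thus $m(r)\ge\lceil\Theta\rceil r$, and $\Theta$ is an
integer. In the same way, $\nu\ge\Theta+1$ cannot hold almost everywhere near $0$. So
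$m(r)\le\Theta r$ for some $r>0$. After decreasing $r$ slightly, we have
$$m(r')=\Theta r'\quad\hbox{for all $r'\le r$,}\qquad\hbox{and}\qquad\mu(\partial B_r)=0.$$

Let $\psi$ be the angle between $L^{(j)}$ and the radial direction. The length of $L^{(j)}\cap B_r$
tends to $\Theta r$, and the integral of $|\cos\psi|$ over it is $\int_0^r\nu_j$, whose lower limit is
at least $\Theta r$. By the Cauchy--Schwarz inequality the integral of $|\sin\psi|$ tends to $0$.
Fix $0<\epsilon<r/2$. Then the radial projection of $L^{(j)}\cap(B_r\setminus B_{\epsilon/2})$ to the
sphere of directions at $x$ has length tending to $0$. By the coarea formula, for large $j$ there are
radii $\epsilon_j\in(\epsilon/2,\epsilon)$ and $r_j\in(r/2,r)$ at which $\nu_j\le\Theta$.

Suppose that the support of $\mu$ has points in $B_{r/2}\setminus\overline{B}_\epsilon$ in
$2\Theta+1$ different directions. Choose disjoint discs about these directions. For each large $j$,
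one of the discs contains no direction of a point of $L^{(j)}$ on $\partial B_{\epsilon_j}$ or
$\partial B_{r_j}$. It contains a concentric disc, of at least half the radius, whose boundary misses
the radial projection. The part of the cone over this disc between the radii $\epsilon_j$ and $r_j$
is a ball which violates \eqref{nonsplit}. Since $\epsilon$ is arbitrary, the support of $\mu$ in
$B_{r/2}$ lies on at most $2\Theta$ radii, together with $x$. Step 1 follows by compactness of $M$.

\smallskip\noindent
\emph{Step 2: Reduction to tangles at finitely many points.}\\
By Step 1 the support lies in a finite graph whose edges $e$ are short geodesic segments. Take a
neighbourhood of it made of balls of radius $\eta$ about the vertices and much thinner tubes about the
edges. It contains $L=L^{(j)}$ for large $j$. In the tube about $e$, choose a cross-sectional disc
transverse to $L$ which meets $L$ in the least possible number $n_e$ of points. Projection to the
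edges gives $\sum n_e(|e|-2\eta)\le(1+\eta)|L|$. The nonnegative integer combinations of the $|e|$ form
a closed discrete set. So, for small $\eta$ and large $j$,
\begin{equation}\label{net}
\sum_e n_e|e|\le a.
\end{equation}
The discs cut the neighbourhood into balls. Hence $L$ is isotopic to a link made of $n_e$ parallel
strands along each edge $e$ and a tangle near each vertex.

\smallskip\noindent
\emph{Step 3: Straightening the tangles.}\\
An \emph{open tangle} is a tangle $U$ in the Euclidean space $T_pM$ which consists, outside a compact
set, of $k$ disjoint rays. Its \emph{excess} is
$$\ex(U)=\lim_{\rho\to\infty}\big(|U\cap B_\rho|-k\rho\big).$$
A union of affine lines has excess $0$. Two open tangles are \emph{equivalent} if they are isotopic
through open tangles with fixed directions of the rays; parallel rays may be braided in the process.
Suppose that we are given an open tangle $U_p$ at each vertex, with $n_e$ rays in the direction of each
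adjacent edge $e$, and braids along the edges which connect these rays. Scaling by $\delta$ and
exponentiating gives a link of length
\begin{equation}\label{assembly}
\sum_e n_e|e|+\delta\sum_p\ex(U_p)+o(\delta).
\end{equation}
By Step 2, $L$ is of this form. An equivalence of a tangle $U_p$ is absorbed by the braids on the edges.

We claim that, up to equivalence, every open tangle is an $R$-linear combination of unions of affine
lines and tangles of negative excess. Use induction on $k$, the case $k=0$ being clear. Let $D$ be the
union of the rays from the origin in the directions of the rays of $U$. Choose one ray of $U$, of
direction $u$. For the direction $u'$ of any other ray, define a curve $c(u')$ with ends in the
directions $u$ and $u'$, at positive distance from $D$, as follows.
\begin{enumerate}
\item[(1)] If $u'=-u$, take a generic affine line parallel to $u$.
\item[(2)] If $u'=u$, take a hairpin parallel to $u$ whose bend is far out in the direction $u$. Its
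excess is negative.
\item[(3)] Otherwise, join $[1,\infty)u$ to $[1,\infty)u'$ by a segment, and translate by a small
positive multiple of $u\times u'$. The excess is $|u-u'|-2<0$.
\end{enumerate}
On a large sphere, the ends of the rays of a given direction lie in a small disc. Regard $u$ as the
north pole. For $u'\ne u$, the radial projection of $c(u')$ runs along a meridian to $u'$, and it
passes any other direction on that meridian on a fixed side. So there are arcs from the chosen end to
all other ends, meeting only at their origin, which follow these routes outside the small discs.

Apply Lemma \ref{star} to these arcs. Inside a small disc, any two choices of an arc differ by a
braid of parallel rays. Hence each resulting tangle is equivalent to $c(u')\cup\epsilon U'$, where
$U'$ has $k-2$ rays and $\epsilon$ is as small as we like. Apply the inductive hypothesis to $U'$. It
involves finitely many tangles and isotopies, all within bounded distance of $D$, so after scaling by
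$\epsilon$ they avoid $c(u')$. Excess is additive, and the claim follows.

We obtain a link with $f\ne0$ in which each $U_p$ is a union of lines or has negative excess. By
\eqref{net}, \eqref{assembly} and the definition of $a$, equality holds in \eqref{net} and every $U_p$
is a union of disjoint lines. So each component of the link follows a closed geodesic, and the link
is $L(\beta)$, up to framing, for a generic decoration of a cycle of length $a$.
\end{proof}

\subsection{The trace and its wheel conditions}

We shall use the following observation several times. Suppose that a curve has length
$a+O(\delta^2)$ and is embedded outside a ball of radius $c\delta$, with $c>0$ fixed. Suppose that it
meets this ball in two almost straight strands, which pass within $o(\delta)$ of the center. A
smoothing in which the strands turn through an angle bounded away from $0$ can be drawn with two
chords of the ball, and this saves a length proportional to $\delta$. So, for small $\delta$,
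\begin{equation}\label{corner}
\hbox{$f$ vanishes on every such smoothing.}
\end{equation}

\begin{prop}\label{trace}
On a cycle of length $a$, the function $\beta\mapsto f(L(\beta))$ defines a linear map
$\bigotimes_i\Lambda_{n_i}\to Q$.
\end{prop}

\begin{proof}
Along a generic isotopy of the $\beta_i$, conditions (i) and (ii) fail at finitely many moments, each
time for one pair of strands. At such a moment $L(\beta)$ changes by one crossing change. By
\eqref{second} we can apply \eqref{corner}. If (ii) fails, both smoothings turn. If (i) fails, then
$\kappa=0$ and the oriented smoothing turns back. So $f(L(\beta))$ does not change. Finally, if
$\kappa=1$, then \eqref{corner} also applies to the term $L_\infty$ at a crossing of one of the braids
$\beta_i$. Thus \eqref{skein} becomes the relation of $\Lambda_{n_i}$ for both values of $\kappa$.
\end{proof}

Part (b) of the next proposition is the counterpart of the cancellation property of \cite{DRV}: the
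value of $f$ does not depend on the radius of a null wheel.

\begin{prop}\label{wheelcond}
Let $Z$ be a cycle of length $a$ which contains $\gamma$ with multiplicity $rn'+n''$, where $n'\ge1$
and $n''\ge0$. Let $h$ be a helix around $\gamma$ of slope $s=j/r$, in lowest terms. Let $W$ be the set
of generic decorations of $Z$ whose braid on $\gamma$ is a wheel braid \eqref{wheelbraid} with these
$s$, $n'$ and $n''$.
\begin{enumerate}
\item[(a)] If $s$ is short, then $f(L(\beta))=0$ for all $\beta\in W$.
\item[(b)] Let $s$ be null. Let $Z_\tau$ be obtained from $Z$ by lowering the multiplicity of $\gamma$
to $n''$ and adding the geodesic $\gamma_\tau=\exp(\tau h)$ with multiplicity $n'$. For all small
$\tau>0$, the cycle $Z_\tau$ is active if and only if $f(L(\beta))\ne0$ for some $\beta\in W$.
\end{enumerate}
\end{prop}

\begin{proof}
Include in $\beta''$ the braids on all the other geodesics of $Z$.

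(a) By \eqref{speed}, $\mathcal Q(h)<0$. So $\mathcal Q$ is negative on $(h+\eta\beta')\cup\eta\beta''$
for small $\eta$, and on a generic perturbation of it. By \eqref{second} the corresponding link can be
drawn with length less than $a$. Now use Proposition \ref{trace}.

(b) For small $\tau>0$ the geodesic $\gamma_\tau$ is prime, has length $r|\gamma|$, and differs from the
geodesics of $Z$ and their reverses. So $Z_\tau$ is a cycle of length $a$. By Proposition \ref{trace}
it is enough to consider finitely many pairs $(\beta',\beta'')$, which we may perturb freely. Fix one
of them, with $\beta''$ satisfying (i), and fix a small $\eta>0$. Consider the curves
$$L(\tau,\delta)=\exp(\tau h+\delta\beta')\cup\exp(\delta\beta''),
\qquad 0<\tau<\tau_0,\quad 0<\delta\le\eta\tau.$$
These are perturbations of size $\delta$ of the geodesics of $Z_\tau$, so they have length
$a+O(\delta^2)$, uniformly in $\tau$. Strands which follow the same unoriented branch of $Z$ stay at
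least a fixed multiple of $\delta$ apart.

Now take two strands which follow nonparallel branches of $Z$ through a point. Near that point their
signed distance is
\begin{equation}\label{distance}
\sigma(\tau)+\delta\big(\ell+O(\tau)\big).
\end{equation}
Here $\sigma$ is an analytic function, the signed distance of the underlying branches of $Z_\tau$, and
$\ell$ is the linear function \eqref{ell} of $(\beta',\beta'')$. Different pairs of strands involve
different pairs of points of the braids, so their functions $\ell$ are not proportional. Perturb
$(\beta',\beta'')$ so that every $\ell$ is nonzero, and so that for any two pairs of strands
$$\ell_1/\ell_2\ne\lim_{\tau\to0^+}\sigma_1(\tau)/\sigma_2(\tau)
\qquad\hbox{whenever $\sigma_2$ is not identically zero.}$$
Then there are $c>0$ and $\tau_0>0$ such that, in each $L(\tau,\delta)$, at most one of the distances
\eqref{distance} is less than $c\delta$ in absolute value. Otherwise there would be two pairs and a
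sequence with $\tau\to0$ along which $\sigma_1/\delta\to-\ell_1$ and $\sigma_2/\delta\to-\ell_2$,
contrary to our choice.

So $L(\tau,\delta)$ has at most one double point, and \eqref{corner} applies to it uniformly if
$\tau_0$ is small. Hence $f$ takes the same value on its two resolutions. With framings carried along
continuously, $f(L(\tau,\delta))$ therefore extends to a locally constant function of $(\tau,\delta)$,
and so it is constant.

For generic $\eta$ and small $\tau$, the link $L(\tau,\eta\tau)$ is $L(\beta)$ for the decoration
$\beta=(h+\eta\beta')\cup\eta\beta''$ of $Z$. For fixed $\tau$ and small $\delta$, the link
$L(\tau,\delta)$ is, up to framing, the link of the decoration of $Z_\tau$ by $\beta'$ and $\beta''$.
Here the normal bundle of $\gamma_\tau$ is identified with that of $h$, and the decoration is generic by
\eqref{distance}. This proves (b).
\end{proof}

\section{The skein modules of spherical 3-manifolds}\label{sec:basis}

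In this section we combine Theorem \ref{wheelthm} with the results of section \ref{sec:short}.
Choose $\cC$ as in Proposition \ref{families}. By part (b) of that proposition, a finite multiset $\bc$
of elements of $\hat\pi$ is the same as a choice, for each $C\in\cC$, of a partition $\lambda^C$ whose
parts are stable for $C$. Decorate each $\gamma_C$ with the braid $\beta_{\lambda^C}$ of Theorem
\ref{wheelthm} for the interval $I_C$, in any generic position, and let $L_\bc$ be the resulting link.
The free homotopy classes of its components form the multiset $\bc$. The empty multiset gives the
empty link.

\begin{thm}\label{main}
Let $M$ be a closed connected oriented 3-manifold with finite fundamental group, and let $\cS(M)$ be
its HOMFLYPT or Dubrovnik skein module. Then
$$\cS(M)\quad\hbox{is a free $\ZZ[v^{\pm1},z^{\pm1}]$-module with basis}\quad
\{L_\bc\mid\hbox{$\bc$ a finite multiset in $\hat\pi$}\}.$$
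In particular, $\cS(M)$ is isomorphic, as an $R$-module, to the symmetric algebra of $R\hat\pi$.
\end{thm}

\begin{proof}
\emph{Step 1: The $L_\bc$ span.}\\
Let $f$ be the projection of $\cS(M)$ onto its quotient by the span of the $L_\bc$, and suppose that
$f\ne0$. By Proposition \ref{exists} there is an active cycle. Choose one of least weight and, subject
to this, with the least number of geodesics.

It contains no geodesic with $d=1$. For such a geodesic the integer $-q$ is a short slope, and every
nonempty closed braid is a wheel braid of any integral slope, with $n''=0$. So Proposition
\ref{wheelcond}(a) would make the cycle inactive.

Move the geodesics, one at a time, to the geodesics $\gamma_C$, $C\in\cC$, along the paths of
Proposition \ref{families}(a), keeping their multiplicities. By Proposition \ref{wheelcond}(b), with
$r=1$ and $n''=0$, being active is a locally constant property along such a path, as long as the moving
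geodesic is different from the others. Suppose that there is a first moment at which it coincides with
another one. Proposition \ref{wheelcond}(b), with $r=1$ and $n''>0$, then shows that adding the two
multiplicities gives an active cycle. It has the same weight and fewer geodesics, which is impossible.
So there is an active cycle of least weight whose geodesics are all of the form $\gamma_C$, $C\in\cC$.

Apply Proposition \ref{trace} to this cycle. The resulting linear map vanishes whenever the braid on
some $\gamma_C$ is a wheel braid with slope in $I_C$. For a short slope this is Proposition
\ref{wheelcond}(a). A null slope in $I_C$ has denominator $r\ge2$, so a nonzero value would give, by
Proposition \ref{wheelcond}(b), an active cycle of smaller weight. By Theorem \ref{wheelthm} the map is
therefore determined by its values on the decorations $(\beta_{\lambda^C})$ with stable parts. These
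values are $f(L_\bc)=0$. So the cycle is not active, a contradiction.

\smallskip\noindent
\emph{Step 2: The $L_\bc$ are linearly independent.}\\
Let $K=\QQ(y)$, and embed $R$ in $K((z))$ by $v=e^{-yz/2}$. Then $\omega\in K[[z]]$, with constant term
$\omega_0=\kappa+y$. Fix $\bc$. For a link $L$ with $k$ null-homotopic components, let
$F_0(L)=\omega_0^k$ if the classes of the other components form $\bc$, and $F_0(L)=0$ otherwise. Then
$F_0$ satisfies \eqref{skein} and \eqref{loop} modulo $z$. It is enough to lift it to an exact solution
$F_\bc$ with values in $K[[z]]$, since the matrix $(F_\bc(L_{\bc'}))$ is then the identity modulo $z$.

We use the following general position result (\cite{Li}; see \cite[Lemma 3.2.1]{KL}). Let $E$ be a
$K$-valued invariant of oriented unframed singular links with one double point. Suppose that $E$
vanishes on kinks, and that
\begin{equation}\label{twopoints}
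E(L_{\times+})-E(L_{\times-})=E(L_{+\times})-E(L_{-\times})
\end{equation}
for all singular links with two double points. Then the signed sum of the values of $E$ along a
generic null-homotopic loop in the space of maps $S^1\sqcup\cdots\sqcup S^1\to M$ is zero.
In our case $\pi_2(M)=0$ and $\pi_1(M)$ is finite, so each component of this space has finite
fundamental group. As $K$ has characteristic $0$, the sum vanishes along every loop. Hence there is a
link invariant $P$ with
\begin{equation}\label{integrate}
P(L_+)-P(L_-)=E(L_\times).
\end{equation}

Now suppose that $F$ satisfies the relations modulo $z^m$, with $m\ge1$. The sum of the rational
self-linking numbers of the components increases by $1$ under a twist. So we may lift $F$ to $K[[z]]$
in such a way that the framing relation holds exactly. Let $E(L_\times)$ be the coefficient of $z^m$ in
\begin{equation}\label{defect}
F(L_+)-F(L_-)-z\big(F(L_0)-\kappa F(L_\infty)\big).
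\end{equation}
It does not depend on the framing. At a kink, \eqref{defect} equals
$-z(F(L\sqcup O)-\omega F(L))$, so $E=0$. Forming the combination \eqref{defect} at two double points,
in either order, and taking the coefficient of $z^m$ gives \eqref{twopoints}. So we obtain $P$ as in
\eqref{integrate}. Average it over the orderings of the components and, if $\kappa=1$, over their
orientations. Replace $F$ by $F-z^mP$. Then \eqref{skein} and the framing relation hold modulo
$z^{m+1}$.

Let $E'(L)$ be the coefficient of $z^m$ in $F(L\sqcup O)-\omega F(L)$. By \eqref{skein} it is unchanged
by crossing changes, so it is a homotopy invariant. By induction on the number of null-homotopic
components there is a homotopy invariant $P'$ with $P'(L\sqcup O)-\omega_0P'(L)=E'(L)$. Then
$F-z^mP'$ satisfies all the relations modulo $z^{m+1}$. Induction on $m$ gives $F_\bc$.
\end{proof}

\begin{remark}
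For the Poincar\'e sphere, $\Gamma$ is the binary icosahedral group. The set $\cC$ consists of four
circles, with $d=10,6,4,2$. Their stable integers are $\{1,2,3,4\}$, $\{1,2\}$, $\{1\}$ and $\{1\}$,
which account for the eight nontrivial conjugacy classes. For $\RR P^3$ there is one circle, with
$d=2$ and $k=1$, and the basis consists of unions of projective lines, in agreement with \cite{Mr1}.
\end{remark}

\begin{remark}
By Theorem \ref{main}, any assignment of Laurent polynomials to the links $L_\bc$ extends uniquely to a
Laurent polynomial invariant of links in $M$ satisfying \eqref{skein} and \eqref{loop}. In particular,
a power series solution of these relations takes Laurent polynomial values on all links as soon as
it does so on the $L_\bc$.
\end{remark}

\end{document}
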